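\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Mod}{{\rm Mod}}

\begin{document}

\title[Stein fillings of generic planar contact $3$-manifolds]{Stein fillings of generic planar contact $3$-manifolds and small cancellation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article we prove that a planar Lefschetz fibration with generic vanishing cycles is the only Stein filling of its boundary.
This holds for any number of holes and any number of singular fibers, and the exceptions have exponentially small probability.
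In particular, for each planar page, almost every Stein fillable contact homology $3$-sphere with that page has a unique symplectic filling up to deformation and blow-up.
We also determine the fillings of generic twisted products of arbitrary planar monodromies, and show that a generic quasipositive braid has a unique quasipositive factorization up to Hurwitz moves.
All of these follow from a small cancellation criterion in the curve graph.
\end{abstract}


\maketitle

\section{Introduction.}

Let $(M,\xi)$ be a closed, connected, cooriented contact $3$-manifold.
A compact symplectic $4$-manifold $(X,\omega)$ with oriented boundary $M$ and $\omega|_\xi>0$ is a (\textit{weak}) \textit{symplectic filling} of $(M,\xi)$.
It is \textit{minimal} if it is not a blow-up.
A \textit{Stein filling} is a Stein domain whose boundary, with its complex tangencies, is $(M,\xi)$; it is always a minimal symplectic filling.
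By Giroux \cite{Gi}, $\xi$ is supported by an open book decomposition.
It is called \textit{planar} if the page can be taken to be a $b$-holed sphere $\Sigma_{0,b}$.

A basic question is which contact manifolds have only one filling.
The first examples were $S^3$ (Eliashberg \cite{El}) and the lens spaces $L(p,1)$ with $p\neq4$ (McDuff \cite{Mc}).
The fillings of all tight lens spaces are now known (see \cite{L} and \cite{ER}).
Christian and Menke \cite{ChM} obtained uniqueness for Legendrian surgeries on knots in $S^3$ stabilized with both signs.
Plamenevskaya and Van Horn-Morris \cite{PV}, Kaloti \cite{K}, Kaloti and Li \cite{KL}, and Plamenevskaya \cite{P} treated special planar monodromies by computing in mapping class groups.
Oba \cite{O} considered a whole class at once, the Stein fillable integral homology spheres with page $\Sigma_{0,4}$.
There a positive factorization has at most two twists that are not boundary parallel.

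In the other direction, Baykur \cite{Ba} recently found planar contact manifolds with infinitely many Stein fillings.
Ozbagci showed that these fillings can be rational homology balls \cite{Oz1}.
He also showed that one Legendrian surgery can turn a planar manifold with a single filling, up to homeomorphism, into one with infinitely many \cite{Oz2}.

We show that uniqueness is nevertheless the rule.
Fix a probability measure $\mu$ on the mapping class group $\Mod(\Sigma)$ whose support is a finite symmetric generating set containing the identity.
In what follows, $w_1,\dots,w_m$ are the positions after $n$ steps of $m$ independent $\mu$-random walks.
A \textit{non-boundary curve} is a simple closed curve that is neither null-homotopic nor boundary parallel.

\begin{theorem}\label{thm: main}
Let $\Sigma=\Sigma_{0,b}$ with $b\geq4$, and let $\mathcal S$ be a finite set of non-boundary curves in $\Sigma$.
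There are $K,\kappa>0$ with the following property.
Let $m\geq2$, $n\geq1$ and $c_1,\dots,c_m\in\mathcal S$, and let $(M,\xi)$ be supported by
\[
(\Sigma,\ t_{w_1(c_1)}t_{w_2(c_2)}\cdots t_{w_m(c_m)}).
\]
Then, with probability at least $1-Km^2e^{-\kappa n}$,
\begin{enumerate}
\item $(M,\xi)$ has a unique Stein filling up to Stein deformation, and a unique symplectic filling up to symplectic deformation and blow-up, and
\item $M$ is hyperbolic, of volume at least $\kappa mn$.
\end{enumerate}
\end{theorem}

The number of singular fibers may thus grow exponentially with $n$.
This order of growth is optimal (Remark \ref{rem: sharp}).
For homology spheres the number of singular fibers is determined by the page, and we obtain the following.

\begin{theorem}\label{thm: homology}
Let $b\geq 4$, and suppose that the open book $(\Sigma_{0,b},t_{c_1}\cdots t_{c_m})$ describes an integral homology $3$-sphere.
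Then so does $(\Sigma_{0,b},t_{w_1(c_1)}\cdots t_{w_m(c_m)})$.
There are $K,\kappa>0$ such that the contact structure it supports satisfies conclusion $(1)$ of Theorem \ref{thm: main} with probability at least $1-Ke^{-\kappa n}$.
\end{theorem}

\begin{remark}
There are finitely many $\Mod(\Sigma_{0,b})$-orbits of curves.
Hence finitely many tuples $(c_1,\dots,c_m)$ produce, in this way, all Stein fillable homology spheres with page $\Sigma_{0,b}$.
From \cite{O} we use only a homological criterion.
The proof of uniqueness given there for $b=4$ takes certain conjugating classes to lie in the subgroup generated by the two given twists.
This is clear only when the two curves meet twice, and we do not rely on that theorem.
\end{remark}

The passage from fillings to mapping classes is provided by the next result.
We write $X(F)$ for the Stein domain determined by a positive factorization $F$.

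\begin{theorem}[Wendl \cite{W}, Niederkr\"uger and Wendl \cite{NW}, Lisi, Van Horn-Morris and Wendl \cite{LVW}]\label{thm: Wendl}
Let $(M,\xi)$ be supported by a planar open book $(\Sigma,\varphi)$.
Every minimal symplectic filling of $(M,\xi)$ is symplectic deformation equivalent to $X(F)$ for some positive factorization $F$ of $\varphi$.
Every Stein filling is Stein deformation equivalent to such an $X(F)$.
\end{theorem}

Our method also applies when the twists are replaced by arbitrary mapping classes, which may have many positive factorizations or none.
It shows that a generic product has no unexpected fillings.

\begin{theorem}\label{thm: sum}
Let $\Sigma=\Sigma_{0,b}$ with $b\geq4$, and let $\varphi_0,\dots,\varphi_m\in\Mod(\Sigma)$.
There are $K,\kappa>0$ such that the following holds with probability at least $1-Ke^{-\kappa n}$.
Up to deformation, the minimal symplectic fillings of the contact manifold supported by
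$(\Sigma,\ \varphi_0\cdot w_1\varphi_1w_1^{-1}\cdots w_m\varphi_mw_m^{-1})$
are exactly the Stein domains
\[
X(F_0\cdot w_1F_1w_1^{-1}\cdots w_mF_mw_m^{-1}).
\]
Here $F_i$ runs over the positive factorizations of $\varphi_iz_i$, and $z_0,\dots,z_m$ run over the products of powers of boundary twists with $z_0\cdots z_m=1$.
\end{theorem}

The central part of the argument does not use planarity.

\begin{theorem}\label{thm: general}
Let $\Gamma$ be $\Mod(\Sigma_{g,b})$ with $b\geq1$, $3g+b\geq4$ and $(g,b)\neq(1,1)$, or a braid group on at least three strands.
Let $\mu$ be a measure on $\Gamma$ as above.
Let $\mathcal T$ be a finite set of right-handed Dehn twists along non-boundary curves, or of positive half twists, respectively.
There are $K,\kappa>0$ such that, for all $m,n\geq 1$ and $\tau_1,\dots,\tau_m\in\mathcal T$, the following holds with probability at least $1-Km^2e^{-\kappa n}$.
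Every positive factorization of
\[
(w_1\tau_1w_1^{-1})\cdots(w_m\tau_mw_m^{-1})
\]
with at most $m$ factors is Hurwitz equivalent to the displayed one.
\end{theorem}

For braids the number of factors is the exponent sum, so the bound on it is no restriction.
A generic quasipositive braid therefore bounds only one positive braided surface.
These are the surfaces realized by complex curves in \cite{R}.
Some $4$-braids bound infinitely many \cite{BV}.
For pages of positive genus, Theorem \ref{thm: general} concerns Lefschetz fibrations only, since Theorem \ref{thm: Wendl} is not available.

The idea of the proof is as follows.
The given factorization draws a path in the curve graph that goes out and back along $m$ long geodesics.
Any other factorization spans this path by a disk with marked points.
We join the marked points to the boundary by nearly shortest slits.
Hyperbolicity then forces the path to run close to itself across an \emph{embedded} arc of the disk.
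Under a small cancellation condition, that arc cuts off one of the original factors, and we use induction.

Long overlaps of this kind were used to estimate commutator length by Calegari and Fujiwara \cite{CF}, and for random elements by Calegari and Walker \cite{CW} and Calegari and Maher \cite{CM}.
We find them with a polygon lemma of Olshanskii \cite{Ol}.
Our probabilistic estimate is an exponential version of the matching estimates in \cite{CM} and in the work of Maher and Sisto \cite{MS}.

Section $2$ collects what we need on mapping class groups, Lefschetz fibrations and random walks.
In Section $3$ we first prove the splitting results, which involve no probability.
We then check their hypothesis for random walks and deduce the theorems above.

\section{Preliminaries.}

\subsection{Mapping class groups.}\label{sec: MCG}

Mapping classes fix the boundary pointwise.
We write $t_c$ for the right-handed Dehn twist along a homotopically non-trivial simple closed curve $c$.
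Our general reference is \cite{FM}.

Throughout, $\Gamma$ is a group as in Theorem \ref{thm: general}.
A \textit{twist} is an element $t_c$ if $\Gamma=\Mod(\Sigma_{g,b})$, and a positive half twist if $\Gamma$ is a braid group.
Let $Z$ be the central subgroup generated by the Dehn twists along boundary components, and put $G=\Gamma/Z$.
Then $G$ is the pure mapping class group of a punctured surface or, for braids, the stabilizer of one puncture in the mapping class group of a punctured sphere.
Two twists with the same non-trivial image in $G$ are equal.
Indeed, a non-trivial Dehn twist determines its curve, and for half twists one compares exponent sums.

Let $(\CC,d)$ be the curve graph of this punctured surface; for the four-punctured sphere it is the Farey graph.
Fix a vertex $o$.
The group $\Gamma$ acts on $\CC$ through $G$, and every twist fixes a vertex.
We use three facts.

First, $\CC$ is $\delta$-hyperbolic for some $\delta\geq1$, and the action is non-elementary \cite{MM}.

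Second, the action of $G$ is \textit{acylindrical}.
This means that for each $C$ there are $R$ and $N_0$ such that, whenever $d(y,y')\geq R$, at most $N_0$ elements of $G$ move both $y$ and $y'$ by at most $C$.
See \cite{Bo}, and \cite[Proposition 5.2]{Os2} for the Farey graph.

Third, $G$ has no non-trivial finite normal subgroup.
Such a subgroup commutes with a power of each Dehn twist, so it fixes every curve.
In our cases the only non-trivial mapping classes fixing every curve are the hyperelliptic involutions of the four-punctured sphere and the twice-punctured torus.
They fix no puncture, so they do not lie in $G$.

We write $|\gamma|$ for the length of a geodesic $\gamma$, and $(x\cdot y)_o$ for the Gromov product.
Two geodesic segments are \textit{$D$-close} if they can be oriented so that their initial points are within $D$ and their terminal points are within $D$.
The following is a special case of Olshanskii's lemma.

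\begin{lemma}[\cite{Ol}; see {\cite[Lemma 3.7]{Os1}}]\label{lem: polygon}
There are constants $D$ and $a_0$, depending only on $\delta$, with the following property.
Let $a\geq a_0$.
Suppose that some sides of a geodesic $r$-gon in $\CC$ are distinguished, and that their total length exceeds $ar$.
Then a distinguished side and some other side contain $D$-close subsegments, each of length at least $10^{-3}a$.
\end{lemma}

We fix such constants, with $D\geq100\delta$.

\subsection{Positive Lefschetz fibrations and open book decompositions.}\label{sec: LF}

A \textit{positive factorization} of $\varphi\in\Gamma$ is a possibly empty tuple $F=(a_1,\dots,a_k)$ of twists with product $\Pi F=a_1\cdots a_k=\varphi$.
A \textit{Hurwitz move} replaces $(a_j,a_{j+1})$ by $(a_{j+1},a_{j+1}^{-1}a_ja_{j+1})$.
We write $\sim$ for the equivalence relation these moves generate, and $FF'$ for concatenation.
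Thus
\begin{equation}\label{eq: slide}
F'F\ \sim\ F\cdot\bigl((\Pi F)^{-1}F'\,(\Pi F)\bigr).
\end{equation}

Let $\Delta$ be a disk with a base point $*\in\del\Delta$ and a set $Q$ of $k$ interior points.
A system of disjoint arcs from $*$ to $Q$ gives generators of $\pi_1(\Delta-Q,*)$ whose product is $\del\Delta$.
Sending them to $a_1,\dots,a_k$ defines the \textit{monodromy homomorphism} $\rho:\pi_1(\Delta-Q,*)\to\Gamma$ of $F$.
Evaluating $\rho$ on any other such system of generators gives a factorization Hurwitz equivalent to $F$.

If $\Gamma=\Mod(\Sigma)$, then $\rho$ is the monodromy of a positive Lefschetz fibration $X(F)\to\Delta$ with boundary open book $(\Sigma,\Pi F)$.
If $\Sigma$ is planar, all vanishing cycles are homologically non-trivial.
Then $X(F)$ is a Stein filling of the contact structure supported by this open book (\cite{LP}, \cite{AO}).
Its deformation class depends only on the Hurwitz class of $F$ (see \cite{LVW}).

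\subsection{Random walks.}

Let $w$ be the position of a $\mu$-random walk after $n$ steps, regarded as an element of $G$.

\begin{lemma}\label{lem: walk}
There are $v,K_0>0$ and $0<\vartheta<1$ such that, for all $n$,
\begin{enumerate}
\item $\Prob[d(o,wo)\leq vn]\leq K_0\vartheta^n$,
\item $\Prob[w^{-1}hw=h']\leq\vartheta^n$ for all $h,h'\in G$ with $h\neq1$, and
\item $\Prob[w=g]\leq\vartheta^n$ for all $g\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \cite[Theorem 1.2]{MT}.

The group $G$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup.
By \cite[Theorem 8.14]{DGO} and \cite[Theorem 1.2]{Os2}, such a group is not inner amenable.
That is, the conjugation representation $\pi$ of $G$ on $\ell^2(G-\{1\})$ has no almost invariant vectors.
Put $T=\sum_g\mu(g)\pi(g)$.
Suppose that unit vectors $u_j$ satisfy $\|Tu_j\|\to1$.
Since $\mu(1)>0$, uniform convexity gives $\|\pi(g)u_j-u_j\|\to0$ for all $g$ in the support of $\mu$, a contradiction.
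Hence $\|T\|<1$.
The probability in (2) is zero or a matrix coefficient of $T^n$, which proves (2).

For (3), fix $h\neq1$ and apply (2) with $h'=g^{-1}hg$.
\end{proof}

\section{Main Results.}

\subsection{Splitting positive factorizations}

Our small cancellation condition is the following.

\begin{definition}\label{def: C}
Let $0<\lambda<1$.
A tuple $(g_1,\dots,g_m)$ in $\Gamma$ satisfies $C(\lambda)$ if there are geodesics $\gamma_i$ from $o$ to $g_io$ and a number $\ell\geq\lambda^{-2}$ such that
\begin{enumerate}
\item $|\gamma_i|\geq\ell$ for all $i$, and
\item if $\sigma\subset\gamma_i$ and $\sigma'\subset\gamma_j$ are subsegments of length at least $\lambda\ell$, and $\sigma$ is $D$-close to $h\sigma'$ for some $h\in G$, then $i=j$ and $h=1$.
\end{enumerate}
\end{definition}

The condition passes to subtuples.
Given such a tuple and elements $\varphi_0,\dots,\varphi_m$ of $\Gamma$, we always write
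\[
f_i=g_i\varphi_ig_i^{-1}\quad(1\leq i\leq m),\qquad P_i=\varphi_0f_1\cdots f_i\quad(0\leq i\leq m),\qquad \varphi=P_m.
\]
Note that $P_{i-1}g_i\varphi_i=P_ig_i$.
Define a path $\beta$ from $o$ to $\varphi o$ as follows.
It begins with a geodesic $[o,\varphi_0o]$.
Then, for $i=1,\dots,m$, it traverses
\[
P_{i-1}\gamma_i,\qquad P_{i-1}g_i[o,\varphi_io],\qquad P_i\gamma_i\ \text{backwards}.
\]
We call $P_{i-1}\gamma_i$ and $P_i\gamma_i$ the two \textit{legs} of index $i$.
The other $m+1$ segments are the \textit{joints}.

\begin{proposition}\label{prop: split}
Let $m,N\geq1$ and $\lambda^{-1}>\max\{3500N,\,D+1,\,a_0\}$.
Suppose that $(g_1,\dots,g_m)$ satisfies $C(\lambda)$ and that $d(o,\varphi_io)\leq N$ for $0\leq i\leq m$.
Let $F$ be a positive factorization of $\varphi$ with $k\leq Nm$ factors.
Then $F\sim F'F''$, where, for some $i\geq1$ and $z\in Z$,
\[
\Pi F'=P_{i-1}(f_iz)P_{i-1}^{-1},\qquad \Pi F''=(\varphi_0z^{-1})f_1\cdots f_{i-1}f_{i+1}\cdots f_m .
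\]
\end{proposition}

\begin{proof}
\textit{Step 1: a disk spanning $\beta$.}
Let $\rho:\pi_1(\Delta-Q,*)\to\Gamma$ be the monodromy homomorphism of $F$.
Let $E$ be the associated flat bundle over $\Delta-Q$ with fiber $\CC$.
Parametrize $\beta$ by $\del\Delta$, starting and ending at $*$.
Since $\beta$ ends at $\rho(\del\Delta)o$, it defines a continuous section $s$ of $E$ over $\del\Delta$.

Over an arc or a disk missing $Q$, parallel transport trivializes $E$, uniquely up to an element of $G$.
So we can measure distances between values of $s$ there.
Explicitly, let $x$ precede $x'$ on $\del\Delta$, and let $\alpha$ be an arc in $\Delta-Q$ from $x$ to $x'$.
Consider the loop that follows $\del\Delta$ from $*$ to $x'$, then $\alpha$ back to $x$, then $\del\Delta$ back to $*$.
Let $A(\alpha)$ be its image under $\rho$.
In the trivialization along $\alpha$,
\begin{equation}\label{eq: transport}
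s=\beta\ \text{ near }x,\qquad s=A(\alpha)^{-1}\beta\ \text{ near }x'.
\end{equation}

The holonomy around $q\in Q$ is a twist, so it fixes a vertex of $\CC$.
This vertex gives a parallel section near $q$, which we denote by $s(q)$.

\textit{Step 2: slitting the disk.}
We construct disks $\Delta=\Delta_0,\Delta_1,\dots,\Delta_k$.
The disk $\Delta_j$ has $k-j$ marked points, carries the pullback of $E$, and has a piecewise geodesic section $s$ over its boundary.

A \textit{slit} of $\Delta_{j-1}$ is an embedded arc from a boundary point $x$ to a marked point $q$ that otherwise avoids the boundary and the marked points.
Its \textit{span} is $d(s(x),s(q))$, measured in the trivialization along the arc.
Choose a slit $\alpha_j$ whose span $l_j$ exceeds the infimum over all slits of $\Delta_{j-1}$ by less than $1$.
Extend $s$ over $\alpha_j$ as a geodesic of length $l_j$, constant near the marked point.
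Cut along $\alpha_j$ to obtain $\Delta_j$.
The marked point becomes a boundary point, and both $E$ and $s$ extend over it.
The cut subdivides at most one geodesic side of the boundary and adds two new ones.

The bundle is trivial over $\Delta_k$.
So $s$ maps $\del\Delta_k$ to a closed geodesic polygon $\mathcal P$ in $\CC$, with
\[
r\leq 3m+1+3k\leq 7Nm
\]
sides.
Each side comes from part of a leg, a joint or a slit.

We claim the following.
Let $x,y\in\del\Delta_k$, with $x$ on a leg and $y$ on a copy of $\alpha_j$, and suppose that $d(s(x),s(y))\leq D$ in $\mathcal P$.
Then the distance $u$ from the initial point of the geodesic $s|\alpha_j$ to $s(y)$ is at most $D+1$.

We may assume $u>0$.
Join $x$ to $y$ by an embedded arc through the interior of $\Delta_k$, and continue along $\alpha_j$ to its marked point.
The interior of $\Delta_k$ embeds in that of $\Delta_{j-1}$, and misses $\alpha_j$ and all marked points.
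So the resulting arc is a slit of $\Delta_{j-1}$.
Its span is at most $D+l_j-u$.
By the choice of $\alpha_j$, this exceeds $l_j-1$, and the claim follows.

\textit{Step 3: finding a thin band.}
Distinguish the sides of $\mathcal P$ that come from legs, and put $a=10^3\lambda\ell$.
Then $a\geq\lambda^{-1}>a_0$.
The distinguished sides have total length at least
\[
2m\ell>7000N\lambda\, m\ell\geq ar .
\]
By Lemma \ref{lem: polygon}, a distinguished side and a different side contain $D$-close subsegments of length at least $\lambda\ell$.
Now $\lambda\ell\geq\lambda^{-1}>\max\{N,D+1\}$.
So the second side does not come from a joint.
It does not come from a slit either, by the claim applied to the two ends of its subsegment.
Hence both sides come from legs.

Join interior points of the two subsegments by an embedded arc through the interior of $\Delta_k$.
This is a properly embedded arc $\alpha$ in $\Delta-Q$, say from $x$ to $x'$ with $x$ preceding $x'$.
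Let the legs through $x$ and $x'$ be $P\gamma_i$ and $P'\gamma_j$, and let the subsegments be $P\sigma$ and $P'\sigma'$.
By \eqref{eq: transport}, $\sigma$ is $D$-close to $h\sigma'$, where
\[
h=P^{-1}A(\alpha)^{-1}P'.
\]
Condition $C(\lambda)$ gives $i=j$ and $h\in Z$.

If $x$ and $x'$ were on the same leg, then $\sigma$ and $\sigma'$ would be $D$-close subsegments of $\gamma_i$ with disjoint interiors.
This is impossible, as they are longer than $D$.
Therefore $P=P_{i-1}$ and $P'=P_i$, and
\[
A(\alpha)=P_iP_{i-1}^{-1}z=P_{i-1}(f_iz)P_{i-1}^{-1},\qquad z=h^{-1}\in Z .
\]

\textit{Step 4: splitting.}
The arc $\alpha$ cuts off a subdisk $\Delta'$ of $\Delta$ not containing $*$.
Choose a system of arcs from $*$ to $Q$ whose first members follow $\del\Delta$ to $x$ and then run inside $\Delta'$ to the points of $Q\cap\Delta'$.
Choose the remaining members outside $\Delta'$.
This system gives $F\sim F'F''$ with $\Pi F'=A(\alpha)$.
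The formula for $\Pi F''=A(\alpha)^{-1}\varphi$ follows.
\end{proof}

\begin{corollary}\label{cor: short}
Let $N$, $\lambda$ and $(g_1,\dots,g_m)$ be as in Proposition \ref{prop: split}.
Let $\varphi_1,\dots,\varphi_m$ be twists, not in $Z$, that move $o$ by at most $N$.
Let $\varphi_0\in Z$.
If $F$ is a positive factorization of $\varphi$ with at most $m$ factors, then $\varphi_0=1$ and $F\sim(f_1,\dots,f_m)$.
\end{corollary}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial.
Write $F\sim F'F''$ as in Proposition \ref{prop: split}.
Since $f_i\notin Z$, the tuple $F'$ is not empty, so $F''$ has at most $m-1$ factors.
By induction, $z=\varphi_0$ and $F''\sim(f_1,\dots,f_{i-1},f_{i+1},\dots,f_m)$.
So $F'$ is a single twist.
It agrees with the twist $P_{i-1}f_iP_{i-1}^{-1}$ in $G$, hence in $\Gamma$, and $z=1$.
Now \eqref{eq: slide} moves it past $f_1,\dots,f_{i-1}$ and turns it into $f_i$.
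\end{proof}

\subsection{Planar pages}

In this subsection $\Gamma=\Mod(\Sigma_{0,b})$ with $b\geq4$.
Let $p,x,y$ be distinct boundary components.
Capping all other components with disks maps $\Gamma$ to the mapping class group of a pair of pants, which is free abelian on the three boundary twists.
Let $r_p^{xy}:\Gamma\to\Z$ record the exponent of the twist at $p$.
Then $r_p^{xy}(t_c)$ is $1$ if $c$ separates $p$ from both $x$ and $y$, and is $0$ otherwise.
These homomorphisms are a form of the multiplicities used in \cite{PV}.

Let $e$ be the sum of all the $r_p^{xy}$.
Since $e(t_c)\geq1$ for every twist, a positive factorization of $\psi$ has at most $e(\psi)$ factors.

For $z\in Z$, the number $r_p^{xy}(z)$ is the exponent of $z$ at $p$.
Write $z\geq0$ if all its exponents are non-negative.
We say that $p$ is \textit{untwisted} for $\psi$ if $r_p^{xy}(\psi)\leq0$ for some $x,y$.
In that case, if $\psi z$ has a positive factorization, the exponent of $z$ at $p$ is non-negative.
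We call $\psi$ \textit{reduced} if every component is untwisted for it.
Twists along non-boundary curves are reduced.
Every mapping class is the product of a reduced one and an element of $Z$.

\begin{proposition}\label{prop: planar}
For each $N\geq1$, the following holds for all sufficiently small $\lambda$, independently of $m$.
Suppose that $(g_1,\dots,g_m)$ satisfies $C(\lambda)$ and that $\varphi_1,\dots,\varphi_m$ are reduced.
Suppose also that $d(o,\varphi_io)\leq N$ and $e(\varphi_i)\leq N$ for $0\leq i\leq m$.
Then every positive factorization $F$ of $\varphi$ satisfies $F\sim F_0F_1\cdots F_m$, where
\[
\Pi F_0=\varphi_0(z_1\cdots z_m)^{-1},\qquad \Pi F_i=f_iz_i\quad(1\leq i\leq m),
\]
for some $z_1,\dots,z_m\geq0$ in $Z$.
\end{proposition}

\begin{proof}
Take $\lambda$ as in Proposition \ref{prop: split}, with $2N$ in place of $N$.
We use induction on $m$, the case $m=0$ being trivial.
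For $m\geq1$, the number of factors of $F$ is at most $e(\varphi)\leq2Nm$.
So $F\sim F'F''$ as in Proposition \ref{prop: split}.
Since $\Pi F'$ is conjugate to $\varphi_iz$ and $\varphi_i$ is reduced, $z\geq0$.
Thus $\varphi_0z^{-1}$ obeys the same two bounds as $\varphi_0$.
The inductive hypothesis gives
\[
F''\sim F_0\cdots F_{i-1}F_{i+1}\cdots F_m .
\]
The product of $F_0\cdots F_{i-1}$ lies in $P_{i-1}Z$.
So \eqref{eq: slide} moves $F'$ past this tuple and turns it into a factorization $F_i$ of $f_iz$.
Put $z_i=z$.
\end{proof}

\begin{lemma}\label{lem: block}
Let $z\in Z$.
\begin{enumerate}
\item If $z$ has exponent $0$ at some component, every positive factorization of $z$ consists of boundary twists.
\item Let $c$ be a non-boundary curve. If $z$ has exponent $0$ at some component on each side of $c$, every positive factorization of $t_cz$ consists of one copy of $t_c$ and boundary twists.
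\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the exponent at $p$ is $0$, then $r_p^{xy}(z)=0$ for all $x,y$.
But every non-boundary curve separates $p$ from some pair $x,y$.

(2) Let $c$ divide the boundary components into sets $A$ and $B$.
Let the exponent of $z$ vanish at $p\in A$ and at $p'\in B$.
Then $r_p^{xy}(t_cz)$ is $1$ if $x,y\in B$, and $0$ otherwise.

Let $c'$ be a non-boundary curve of the factorization.
Its side not containing $p$ has at least two components, and any two of them lie in $B$.
So this side is contained in $B$.
Likewise the side not containing $p'$ is contained in $A$.
These two sides are different, so $c'$ also induces the partition $A\cup B$.

Taking $x\in A-\{p\}$ shows that the boundary twist at $p$ does not occur.
Taking $x,y\in B$ then shows that exactly one non-boundary curve $c'$ occurs.
Hence $t_{c'}=t_c$ in $G$, and $c'=c$.
\end{proof}

The next statement says that the Legendrian surgeries along the curves $g_i(c_i)$ create no new fillings.

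\begin{corollary}\label{cor: surgery}
In Proposition \ref{prop: planar}, let $\varphi_i=t_{c_i}$ for $i\geq 1$, with $c_i$ a non-boundary curve.
Suppose that each side of each $c_i$ contains a component that is untwisted for $\varphi_0$.
Then every positive factorization of $\varphi$ is Hurwitz equivalent to a positive factorization of $\varphi_0$ followed by $(t_{g_1(c_1)},\dots,t_{g_m(c_m)})$.
\end{corollary}

\begin{proof}
Let $p$ be untwisted for $\varphi_0$.
The class $\varphi_0(z_1\cdots z_m)^{-1}$ has a positive factorization, and all $z_i\geq0$.
So every $z_i$ has exponent $0$ at $p$.
The curves $c_i$ and $g_i(c_i)$ induce the same partition of the boundary.
By Lemma \ref{lem: block}(2), $F_i$ consists of $t_{g_i(c_i)}$ and boundary twists.
The latter are central, and we move them into $F_0$.
\end{proof}

The same condition controls the geometry of the $3$-manifold.

\begin{proposition}\label{prop: hyperbolic}
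There is $\epsilon>0$, depending only on $b$, such that the following holds for each $N\geq 1$ and all sufficiently small $\lambda$.
Let $m\geq2$, and let $(g_1,\dots,g_m)$ satisfy $C(\lambda)$.
Let $\varphi_0\in Z$, and let $\varphi_1,\dots,\varphi_m\notin Z$ move $o$ by at most $N$.
Then the manifold $M$ with open book $(\Sigma_{0,b},\varphi)$ is hyperbolic, of volume at least $\epsilon m\ell$.
\end{proposition}

\begin{proof}
Consider two consecutive legs of the bi-infinite path $\bigcup_{j\in\Z}\varphi^j\beta$.
Their adjacent ends are within $N$.
Either their indices differ, or they are a common translate of $\gamma_i$ and $f_i\gamma_i$.
In both cases $C(\lambda)$ forbids $D$-close subsegments of length $\lambda\ell$.
So the Gromov product at each junction is at most $\lambda\ell+O(N)$, where the implied constant depends only on $\delta$.
The local-to-global estimate for broken geodesics in a hyperbolic space gives, for small $\lambda$ and all $j\geq1$,
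\[
d(o,\varphi^jo)\geq 2mj\bigl(\ell-2\lambda\ell-O(N)\bigr)\geq jm\ell .
\]
Thus $\varphi$ is pseudo-Anosov, and the interior of its mapping torus is a cusped hyperbolic manifold.

For a puncture $p$, let $\bar d_p$ be the stable translation length of $\varphi$ on the graph of arcs with an endpoint at $p$.
Sending an arc to a curve disjoint from it is coarsely Lipschitz and coarsely equivariant.
So $\bar d_p$ is at least a constant times $m\ell$.
By Futer and Schleimer \cite{FS}, the area and the height of the maximal cusp torus at $p$ are both comparable to $\bar d_p$, with multiplicative constants depending only on $b$.
Every slope other than the boundary of the fiber has length at least the height.
Its \textit{normalized length}, the length divided by the square root of the area, is therefore at least a constant times $\sqrt{m\ell}$.

The manifold $M$ is a Dehn filling of the mapping torus along such slopes.
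By Hodgson and Kerckhoff \cite{HK}, if all normalized lengths exceed a constant depending only on the number of cusps, the filling is hyperbolic and the volume drops by less than $1$.
The mapping torus has volume at least half the area of a maximal cusp torus.
Since $\ell\geq\lambda^{-2}$ is large, the proposition follows.
\end{proof}

\subsection{Small cancellation for random walks}

We return to a general $\Gamma$ as in Section \ref{sec: MCG}.

\begin{proposition}\label{prop: random}
For each $0<\lambda<1$ there are $K,\kappa>0$ such that, for all $m,n\geq1$, the tuple $(w_1,\dots,w_m)$ satisfies $C(\lambda)$, with $\ell=vn$, with probability at least $1-Km^2e^{-\kappa n}$.
\end{proposition}

\begin{proof}
By enlarging $K$, we may assume that $n$ is large.
Fix a geodesic $[o,y]$ for each vertex $y$, parametrized by arc length, and put $\gamma_i=[o,w_io]$.
Let $S\geq1$ bound $d(o,go)$ for $g$ in the support of $\mu$.
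Constants written $O(1)$ depend only on $\delta$, $D$ and $S$.
By Lemma \ref{lem: walk}(1), part (1) of Definition \ref{def: C} fails with probability at most $mK_0\vartheta^n$.

Put $L=\lambda vn$, and suppose that part (2) fails for $i$, $j$ and $h$.
Geodesics with close endpoints fellow travel.
So there are an interval $I$ of length $9L/10$ and an isometry $\theta$ of $\R$ such that
\begin{equation}\label{eq: match}
d\bigl(\gamma_i(u),\,h\gamma_j(\theta u)\bigr)=O(1)\qquad(u\in I).
\end{equation}
There are two cases.
\begin{enumerate}
\item[(a)] $j=i$, $h\neq1$, and $\theta$ is a translation by less than $L/10$ in absolute value.
\item[(b)] $j\neq i$, or $\theta$ is a reflection, or $\theta$ is a translation by at least $L/10$ in absolute value.
\end{enumerate}
In case (b), shrink $I$ to length $L/10$.
If $j=i$, we can do this so that $I$ and $\theta I$ have disjoint interiors.
After exchanging them and inverting $h$ if necessary, we may then assume that $\theta I$ precedes $I$.

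In both cases, divide $I$ at points $u_1<u_2$ into equal parts $I_1,I_2,I_3$.
Let $x_t\in G$ be the position of the $i$th walk at time $t$, so that $x_n=w_i$.
The Gromov product $(x_to\cdot x_no)_o$ goes from $0$ to $|\gamma_i|$ in steps of size at most $S$.
Let $t$ and $t'$ be the first times at which it is at least $u_1$ and at least $u_2$, respectively.
Then
\begin{equation}\label{eq: gap}
t'-t\geq \frac{L}{30S}-1 .
\end{equation}
Put
\[
\eta=[o,x_to],\qquad U=x_t^{-1}x_{t'},\qquad \zeta=[o,x_{t'}^{-1}x_no].
\]
By thinness of triangles, $\gamma_i([0,u_1])$ lies within $O(1)$ of $\eta$, and $\gamma_i([u_2,|\gamma_i|])$ lies within $O(1)$ of $x_{t'}\zeta$.

Fix a sufficiently large constant $C=O(1)$.
Let $R$ and $N_0$ be the acylindricity constants for $2C$.
For geodesics $\alpha,\alpha'$ of length at most $Sn$, let $H(\alpha,\alpha')$ be the set of $g\in G$ that carry some two vertices of $\alpha$, at distance at least $R$ from each other, to within $C$ of vertices of $\alpha'$.
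Once the four vertices are chosen, there are at most $N_0$ such $g$.
Hence
\[
|H(\alpha,\alpha')|\leq N_0(Sn+1)^4 .
\]

In case (a), the intervals $I_1\cap\theta^{-1}I_1$ and $I_3\cap\theta^{-1}I_3$ have length at least $L/5$.
Applying \eqref{eq: match} on them gives $h\in H(\eta,\eta)$ and $x_{t'}^{-1}hx_{t'}\in H(\zeta,\zeta)$.
That is,
\begin{equation}\label{eq: a}
U^{-1}(x_t^{-1}hx_t)U\in H(\zeta,\zeta)\quad\text{for some } h\in H(\eta,\eta)-\{1\}.
\end{equation}

In case (b), put $\eta'=\gamma_j$ if $j\neq i$, and $\eta'=\eta$ if $j=i$.
Then $\gamma_j(\theta I)$ lies within $O(1)$ of $\eta'$.
Applying \eqref{eq: match} on $I_1$ and on $I_3$ gives $h\in H(\eta',\eta)$ and $x_{t'}^{-1}h\in H(\eta',\zeta)$.
Hence
\begin{equation}\label{eq: b}
U\in x_t^{-1}\,H(\eta',\eta)\,H(\eta',\zeta)^{-1}.
\end{equation}

Now fix $i,j,t,t'$ satisfying \eqref{eq: gap}.
Condition on all increments of all the walks, except those of the $i$th walk between times $t$ and $t'$.
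This determines $x_t$, $\eta$, $\eta'$ and $\zeta$, while $U$ remains a random walk of $t'-t$ steps.
By Lemma \ref{lem: walk}(2) and (3), each of \eqref{eq: a} and \eqref{eq: b} has probability at most
\[
N_0^2(Sn+1)^8\,\vartheta^{\lambda vn/(30S)-1}.
\]
Summing over the at most $m^2(n+1)^2$ choices of $i,j,t,t'$ proves the proposition.
\end{proof}

\subsection{Proofs of the main results}

In each proof the classes $\varphi_i$ range over a finite set.
We choose $N$ bounding $d(o,\varphi_io)$ on this set and, for planar pages, also $e(\varphi_i)$.
We then choose $\lambda$ small enough for the results above.
By Proposition \ref{prop: random}, it suffices to prove the conclusion when $(g_1,\dots,g_m)=(w_1,\dots,w_m)$ satisfies $C(\lambda)$ with $\ell=vn$.

\begin{proof}[Proof of Theorem \ref{thm: main}]
Take $\varphi_0=1$ and $\varphi_i=t_{c_i}$.
Every boundary component is untwisted for the identity, and its only positive factorization is the empty one.
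By Corollary \ref{cor: surgery}, the monodromy has a single Hurwitz class of positive factorizations.
Theorem \ref{thm: Wendl} gives (1).
Proposition \ref{prop: hyperbolic} gives (2), after decreasing $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: homology}]
By \cite[Proposition 3.8]{O}, the open book describes a homology sphere if and only if $m=b-1$ and the Lefschetz fibration has trivial first homology.
This says that the classes $[c_i]$ form a basis of $H_1(\Sigma_{0,b};\Z)$.
Since $\Mod(\Sigma_{0,b})$ acts trivially on this group, the first assertion follows.

Boundary parallel curves among the $c_i$ are not moved by the $w_i$.
Let $\varphi_0\in Z$ be the product of their twists.
The class of a non-boundary curve is, up to sign, the sum of the boundary components on either of its sides.
By linear independence, each side of each non-boundary $c_i$ contains a component at which $\varphi_0$ has exponent $0$.
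So Corollary \ref{cor: surgery} applies to $\varphi_0$ and the non-boundary curves.

Since $m<b$, some exponent of $\varphi_0$ is $0$.
By Lemma \ref{lem: block}(1), the positive factorization of $\varphi_0$ is unique up to order.
So there is again a single Hurwitz class, and Theorem \ref{thm: Wendl} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sum}]
Each listed tuple is a positive factorization of the monodromy, so it gives a Stein filling.
For the converse, note that the statement is unchanged if an element of $Z$ is transferred from $\varphi_i$ to $\varphi_0$.
We may therefore assume that $\varphi_1,\dots,\varphi_m$ are reduced.
Now apply Theorem \ref{thm: Wendl} and Proposition \ref{prop: planar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: general}]
Apply Corollary \ref{cor: short} with $\varphi_0=1$ and $\varphi_i=\tau_i$.
\end{proof}

\begin{remark}\label{rem: sharp}
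An exponential bound on $m$ is needed in Theorem \ref{thm: main}.
Let $c_1,c_2,c_3,\dots$ repeat periodically the three interior curves of a lantern relation in $\Sigma_{0,b}$.
Three given walks all end at the identity with probability at least $\mu(1)^{3n}$.
So if $m\,\mu(1)^{3n}\to\infty$, then with probability tending to $1$ the factorization admits a lantern substitution.
This gives a second Stein filling, with a different Euler characteristic.
\end{remark}

\begin{remark}
Exceptions to Theorem \ref{thm: general} occur even for $m=2$, and with arbitrarily complicated curves.
Let $s$ and $t$ be Dehn twists along any two curves with geometric intersection number at least $2$.
They generate a free group \cite{I}, and
\[
s\cdot(ts^{-1})\,t\,(ts^{-1})^{-1}=(sts^{-1})\cdot(tst^{-1}).
\]
Send $s$ and $t$ to two different transpositions in the symmetric group on three letters.
Both factors on the right go to the third transposition, so the subgroup they generate does not contain $s$.
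Hence these two factorizations are not Hurwitz equivalent.
\end{remark}

\end{document}
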